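\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}
\title[Interior $W^{2,1}$ estimate]{Interior $W^{2,1}$ estimate for special Lagrangian and sum Hessian equations without admissibility in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior area estimate, and hence an interior $W^{2,1}$ estimate, for classical solutions of the special Lagrangian equation with any phase in any dimension. No convexity of any kind is assumed. The method gives a $W^{2,1}$ estimate on every branch of a class of sum Hessian equations which contains $\sigma_3/\sigma_1=1$. We deduce that a uniformly convergent sequence of classical solutions of the special Lagrangian equation converges in $W^{2,1}_{\rm loc}$, and smoothly outside a closed set of dimension at most $n-1$. This dimension is sharp. Pointwise Hessian estimates and a rigidity theorem follow.
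\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with interior estimates of second derivatives for the special Lagrangian equation
\begin{equation}\label{slag}
F(D^2u):=\sum_{j=1}^n\arctan\lambda_j(D^2u)=\Theta\quad\text{in }B_5\subset\RR^n,
\end{equation}
and for related equations. Here $\lambda_j(A)$ are the eigenvalues of a symmetric matrix $A$. We write $\sigma_j(A)$ for their $j$-th elementary symmetric function. Since
\begin{equation}\label{det}
\det(I+iA)=\sum_{j=0}^n i^j\sigma_j(A)=\sqrt{\det(I+A^2)}\;e^{iF(A)},
\end{equation}
Eq.~\eqref{slag} is one branch of a linear relation among the $\sigma_j(D^2u)$. For $n=3,4$, the Hessian quotient equation $\sigma_3=\sigma_1$ has the three branches $\Theta=0,\pm\pi$, and the admissible one is $\Theta=\pi$. The phase $\Theta$ is \emph{subcritical} if $|\Theta|<(n-2)\pi/2$. The \emph{gradient graph} of $u$ is $\Gamma_u=\{(x,Du(x))\}$, and its area element is $\sqrt{\det(I+(D^2u)^2)}\,dx$.

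Our main result bounds the area of $\Gamma_u$ for every phase. It requires only that $F(D^2u)$ oscillate by less than $\pi$.

\begin{thm}\label{thm-area}
Let $n\ge2$, $\Theta\in\RR$ and $\delta>0$. Let $u\in C^2(B_5)$ satisfy
\begin{equation}\label{almost}
|F(D^2u)-\Theta|\le\frac\pi2-\delta\quad\text{in }B_5.
\end{equation}
Then
\begin{equation}\label{area}
\int_{B_1}|D^2u|\,dx\le\int_{B_1}\sqrt{\det(I+(D^2u)^2)}\,dx\le C\big(1+\|Du\|_{L^\infty(B_3)}\big)^N,
\end{equation}
where $N=N(n)$ and $C=C(n,\delta)$. Both integrals are also bounded in terms of $n$, $\delta$ and a modulus of continuity of $u$ in $B_5$.
\end{thm}

The area bound makes geometric measure theory available, and we obtain a compactness and partial regularity theorem.

\begin{thm}\label{thm-compact}
Let $\Omega\subset\RR^n$ be open and connected. Let $u_\nu\in C^2(\Omega)$ solve $F(D^2u_\nu)=\Theta$ and converge locally uniformly to $u$. Then $u$ is locally Lipschitz, and the following hold.
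\begin{enumerate}
\item $u\in W^{2,1}_{\rm loc}(\Omega)$, and each minor of $D^2u_\nu$ converges in $L^1_{\rm loc}(\Omega)$ to the same minor of $D^2u$.
\item There is a relatively closed set $S$, of Hausdorff dimension at most $n-1$, such that $u$ is analytic in $\Omega\setminus S$ and $u_\nu\to u$ in $C^\infty_{\rm loc}(\Omega\setminus S)$.
\item $\Gamma_u$ defines a special Lagrangian, hence locally area-minimizing, current without boundary in $\Omega\times\RR^n$. Its regular set is connected.
\item $u$ is $C^1$ outside a relatively closed set of Hausdorff dimension at most $n-2$.
\end{enumerate}
\end{thm}

Two pointwise estimates follow. The second extends Savin's small perturbation theorem \cite{Sa} for this equation, because closeness to a quadratic is required only on a set of positive measure.

\begin{thm}\label{thm-C2}
Let $u\in C^2(B_5)$ solve Eq.~\eqref{slag} with $\|u\|_{C^1(B_5)}\le K$, and let $\rho>0$.
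\begin{enumerate}
\item For each $d>n-1$, we have $|D^2u|\le C(n,\Theta,K,\rho,d)$ in $B_1$ outside finitely many balls whose radii satisfy $\sum r_i^d\le\rho$.
\item There are $\eps,C>0$, depending only on $n,\Theta,K,\rho$, with the following property. If $|\{x\in B_1:|u-q|\le\eps\}|\ge\rho$ for some quadratic polynomial $q$, then $|D^2u|\le C$ in all of $B_1$.
\end{enumerate}
\end{thm}

On the admissible branches, interior $C^2$ estimates are now well understood. For Eq.~\eqref{slag} with $|\Theta|\ge(n-2)\pi/2$, they are due to Warren--Yuan \cite{WaY} and Wang--Yuan \cite{WY14}. Chen--Warren--Yuan \cite{CWY} treated convex solutions. Mei--Yan \cite{MY} proved the estimate in all dimensions for admissible, semi-convex solutions of $\sigma_3/\sigma_l=1$, $l=1,2$, and of $\sigma_3+\sigma_2=f$. Dong--Zhang \cite{DZ} treated semi-convex solutions for the quotients $\sigma_k/\sigma_l$ with $k-l\le2$. Semi-convexity was then removed by Li--Wu \cite{LW1} for $\sigma_2=1$, and by Qiu--Yan \cite{QY} and Li--Wu \cite{LW2} for $\sigma_k/\sigma_l=1$ with $k-l\le 2$.

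For subcritical phases the level set of $F$ is not convex \cite{Y}, and the usual estimates fail.
Nadirashvili--Vl\u adu\c t \cite{NV} and Wang--Yuan \cite{WY13} constructed singular $C^{1,\alpha}$ solutions, and \cite{WY13} shows that there is no interior $C^2$ estimate. Mooney--Savin \cite{MS} found a viscosity solution whose gradient jumps across a surface. Fan--Li--Wang \cite{FLW} showed that the oscillation of an analytic solution controls no modulus of continuity.

The positive results known to us need either dimension three or an assumption on the Hessian. In dimension three, Li--Wei \cite{LiWei} proved a gradient estimate for solutions of small height, and Fan \cite{Fan} proved that semi-convex $W^{2,1}$ viscosity solutions have smooth area-minimizing gradient graphs. In general dimension, Mooney--Shankar \cite{MSh} assume a lower bound on the Hessian, and the partial regularity theorem of Bhattacharya--Orriols--Skorobogatova \cite{BOS} assumes a two-sided bound. This leaves a basic question.

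\medskip
{\it Without admissibility or semi-convexity, is there any interior estimate for $D^2u$ in arbitrary dimension?}
\medskip

Theorem \ref{thm-area} answers it for Eq.~\eqref{slag}. The proof does not use the minimality of $\Gamma_u$, and it applies equally to the sum Hessian equation
\begin{equation}\label{sum}
P(D^2u):=\sum_{j=0}^kc_j\sigma_j(D^2u)=f(x,u,Du),\qquad c_j\in\RR.
\end{equation}
Put $p(t)=P(tI)=\sum_jc_j\binom njt^j$.

\begin{thm}\label{thm-sum}
Let $2\le k\le n$. Let $\mathcal K\subset\RR$ be a compact set such that $p-a$ has $k$ distinct real roots for every $a\in\mathcal K$. Let $f$ be any function with values in $\mathcal K$, and let $u\in C^2(B_5)$ be any solution of Eq.~\eqref{sum}. Then
\[
\int_{B_1}|D^2u|\,dx\le C\big(1+\|Du\|_{L^\infty(B_3)}\big)^N,
\]
where $N=N(n)$ and $C=C(n,P,\mathcal K)$. The same bound holds for all minors of $D^2u$ of order at most $k-1$.
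\end{thm}

\begin{rem}
Among the equations in \cite{MY}, Theorem \ref{thm-sum} covers all branches of $\sigma_3=\sigma_1$. It also covers all branches of $\sigma_3+\sigma_2=f$ when $f$ ranges in a compact subset of $\big(0,\frac{2n(n-1)}{3(n-2)^2}\big)$. For $k\le3$, and for Eq.~\eqref{slag} with $n=3$ and subcritical phase, Section \ref{sec-3} can be replaced by the identity $2\sigma_2(D^2u)=\partial_{ab}(u_au_b)-\Delta|Du|^2$. That shortcut is special to minors of order two.
\end{rem}

\begin{rem}
The functions $\nu^{-1}\sin(\nu x_1)$ are bounded in $C^1$ and unbounded in $W^{2,1}$. They satisfy $|F|<\pi/2$, and $\sigma_k=0$ for $k\ge2$. So Theorem \ref{thm-area} fails for $\delta=0$, and Theorem \ref{thm-sum} fails without the word ``distinct''.

The modulus of continuity in Theorem \ref{thm-area} cannot be replaced by $\|u\|_{L^\infty}$. Indeed, for solutions of Eq.~\eqref{slag}, the monotonicity formula and the connectedness of $\Gamma_u$ bound the diameter of $Du(B_{1/2})$ in terms of the area over $B_1$. We would thus obtain a gradient estimate, contrary to \cite{FLW}.
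\end{rem}

The dimension bound in Theorem \ref{thm-compact} (2) is attained for every subcritical phase.

\begin{thm}\label{thm-example}
Let $n\ge3$ and $|\Theta|<(n-2)\pi/2$. In some ball there are analytic solutions of $F(D^2u)=\Theta$ whose uniform limit is not $C^{1,1}$ near any point of an analytic hypersurface.
\end{thm}

\begin{rem}
Our results concern classical solutions and their limits. They do not cover all viscosity solutions. By Theorem \ref{thm-compact} (4), the solution in \cite{MS} is not such a limit, nor are its extensions to higher dimensions by quadratic terms. We do not know whether \eqref{area} has an analogue for viscosity solutions in arbitrary dimension.
\end{rem}

Interior estimates give rigidity theorems by scaling. For admissible, semi-convex solutions of Hessian quotient equations, see \cite{MY,QYZZ}. Here we assume nothing about the Hessian.

\begin{thm}\label{thm-rigid}
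Let $u\in C^2(\RR^n)$ solve $F(D^2u)=\Theta$ with $|Du(x)|\le K(1+|x|)$.
\begin{enumerate}
\item $\Gamma_u$ has Euclidean volume growth, and every subsequential limit of $R^{-2}u(Rx)$ as $R\to\infty$ is homogeneous of degree two.
\item Let $E\subset\RR^n$ be measurable with $\limsup_{R\to\infty}R^{-n}|E\cap B_R|>0$, for example an open cone. If $u-q=o(|x|^2)$ as $|x|\to\infty$ in $E$ for some quadratic polynomial $q$, then $u$ is a quadratic polynomial.
\end{enumerate}
\end{thm}

We now describe the proof of Theorem \ref{thm-area}. By \eqref{det}, the area element is dominated by a linear combination of the $\sigma_j(D^2u)$. On an admissible branch one integrates by parts and uses the positivity of the Newton tensors to descend from $\sigma_j$ to $\sigma_{j-1}$, as in \cite{TW,WY14}. At a subcritical phase these tensors have no sign. Their entries are bounded only by the area element itself, so the argument returns to its starting point with a large constant.

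To break this circle, we move both derivatives onto the test function, so that $u$ appears undifferentiated. We then split $u$ into a smooth function and a uniformly small one. The small part costs a small multiple of the area. The smooth part joins the test function, and the order of the minor drops by one. After at most $n$ steps no minor is left. All losses are polynomial, so the small multiple of the area can be absorbed. Pairing a uniformly small function with minors that are already known to be bounded in $L^1$ is familiar from proofs of weak continuity, see e.g.\ \cite{BT}. The point here is that a quantitative form of this argument produces the $L^1$ bound.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec-2} collects notation and known results. Section \ref{sec-3} proves the interpolation inequality for minors, and Section \ref{sec-4} proves the algebraic lemma needed for Eq.~\eqref{sum}. Theorems \ref{thm-area} and \ref{thm-sum} are proved in Section \ref{sec-5}, and Theorem \ref{thm-compact} in Section \ref{sec-6}. Section \ref{sec-7} constructs the singular solution. Section \ref{sec-8} contains the pointwise estimates and the rigidity theorem.

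\section{Preliminaries}\label{sec-2}

For $I,J\subset\{1,\dots,n\}$ with $|I|=|J|=j$, let $[A]_{IJ}$ be the corresponding minor of $A$. It equals $1$ if $j=0$. For symmetric $A$ define
\[
V_m(A)=\Big(\sum_{|I|=|J|\le m}[A]_{IJ}^2\Big)^{1/2}=\Big(\sum_{j=0}^m\sigma_j(A^2)\Big)^{1/2}.
\]
The second equality is the Cauchy--Binet formula. Thus $|A|\le V_1\le\dots\le V_n=\sqrt{\det(I+A^2)}$. We set $\sigma_j=0$ for $j<0$. The norm $\|\varphi\|_{C^m}$ is the largest supremum norm of a partial derivative of order at most $m$.

\begin{lem}\label{lem-parts}
Let $u\in C^2(\Omega)$, $\varphi\in C_c^\infty(\Omega)$ and $|I|=|J|=j\ge1$. Let $U^{ab}$, for $a\in I$ and $b\in J$, be the cofactors of the matrix $(u_{ab})_{a\in I,b\in J}$. Then
\[
\int\varphi\,[D^2u]_{IJ}\,dx=\frac1j\sum_{a\in I,\,b\in J}\int u\,\varphi_{ab}\,U^{ab}\,dx.
\]
\end{lem}

\begin{proof}
By approximation we may take $u$ smooth. The Piola identity for the map $(u_a)_{a\in I}$ in the variables $(x_b)_{b\in J}$ gives $\sum_b\partial_bU^{ab}=0$. Exchanging $I$ and $J$ gives $\sum_a\partial_aU^{ab}=0$. Hence $j[D^2u]_{IJ}=\sum U^{ab}u_{ab}=\sum\partial_{ab}(uU^{ab})$.
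\end{proof}

\begin{lem}[\cite{GG}]\label{lem-iter}
Let $\beta>0$, and let $\Phi\ge0$ be bounded on $[1,2]$. If $\Phi(r)\le\frac12\Phi(R)+A(R-r)^{-\beta}$ for all $1\le r<R\le2$, then $\Phi(1)\le C(\beta)A$.
\end{lem}

\begin{proof}
Iterate along $r_i=2-\gamma^i$, where $\gamma^{-\beta}=3/2$.
\end{proof}

\begin{lem}[Grace--Walsh--Szeg\H o, see {\cite[\S3.4]{RS}}]\label{lem-GWS}
Let $H(z_1,\dots,z_m)$ be a symmetric complex polynomial which is affine in each variable. If $\operatorname{Im}z_j\ge0$ for all $j$, then $H(z_1,\dots,z_m)=H(\zeta,\dots,\zeta)$ for some $\zeta$ with $\operatorname{Im}\zeta\ge0$.
\end{lem}

The remaining facts are needed only from Section \ref{sec-6} on. Write $z=x+iy$, $dz=dz_1\wedge\dots\wedge dz_n$ and $\Pi(x,y)=x$. A $C^2$ solution of Eq.~\eqref{slag} is analytic \cite{Mo}, and its gradient graph is calibrated by $\operatorname{Re}(e^{-i\Theta}dz)$. Locally integral currents calibrated by this form are called \emph{special Lagrangian}. They have Lagrangian tangent planes and are locally area-minimizing \cite{HL}.

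\begin{lem}\label{lem-gmt}
Let $T_\nu$ be special Lagrangian currents of phase $\Theta$, without boundary in an open subset of $\RR^{2n}$, and with locally uniformly bounded mass.
\begin{enumerate}
\item A subsequence converges to a current $T$ of the same kind. The mass measures converge weakly, and the supports converge locally in the Hausdorff sense.
\item $\spt T=\Reg T\cup\Sing T$, where $\Sing T$ is relatively closed with Hausdorff dimension at most $n-2$, and $\Reg T$ is an embedded analytic submanifold on which the multiplicity is locally constant.
\item Near a compact subset of $\Reg T$ on which the multiplicity is one, $\spt T_\nu$ is, for large $\nu$, a single normal graph over $\Reg T$, and it converges smoothly.
\end{enumerate}
\end{lem}

Part (1) follows from the compactness theorem for minimizing currents and the monotonicity formula \cite{Si}. Part (2) is Almgren's theorem \cite{Alm}, together with \cite{Mo}. Part (3) is Allard's theorem \cite{All}.

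\begin{lem}[Fu's uniqueness theorem \cite{Fu}]\label{lem-fu}
Let $T$ be a locally integral $n$-current in $\Omega\times\RR^n$ with Lagrangian tangent planes and $\partial T=0$. Suppose that $\Pi:\spt T\to\Omega$ is proper, and that $T(\phi\,dx_1\wedge\dots\wedge dx_n)=0$ for all $\phi\in C_c^\infty(\Omega\times\RR^n)$. Then $T=0$.
\end{lem}

\begin{lem}[\L ojasiewicz \cite{Lo}, Borel--Haefliger \cite{BH}]\label{lem-BH}
Let $E$ be a nonempty compact real analytic subset of an analytic submanifold of $\RR^m$, with $\dim E=d$. Then $E$ is homeomorphic to a finite polyhedron, and so is a retract of a neighborhood in $\RR^m$. Moreover, $H_d(E;\mathbb Z/2)\ne0$.
\end{lem}

\section{An interpolation inequality for minors}\label{sec-3}

In this section $u$ satisfies no equation. We assume only that
\begin{equation}\label{K}
u\in C^2(B_3),\qquad |u|+|Du|\le K\ \text{ in }B_3,\qquad K\ge1.
\end{equation}
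Constants $C$ depend only on $n$. Put $N_j=2^jj!-1$ and $N=N_n$.

\begin{lem}\label{lem-interp}
Let $|I|=|J|=j$ and $0<\eta\le1$. For every $\varphi\in C_c^\infty(B_2)$ with $\|\varphi\|_{C^{2j}}\le1$,
\begin{equation}\label{interp}
\Big|\int\varphi\,[D^2u]_{IJ}\,dx\Big|\le\eta\int_{\spt\varphi}V_j(D^2u)\,dx+C\Big(\frac K\eta\Big)^{N_j}.
\end{equation}
\end{lem}

\begin{proof}
We use induction on $j$. For $j=0$ the left side is at most $|B_2|$.

Let $j\ge1$ and $\tau=\eta/(2jK)\le1/2$. Let $v$ be the mollification of $u$ at scale $\tau$. Then
\[
|u-v|\le K\tau\ \text{ in }B_2,\qquad\|v\|_{C^{2j-2}(B_2)}\le CK\tau^{2-2j}.
\]
By Lemma \ref{lem-parts},
\[
\int\varphi\,[D^2u]_{IJ}=\frac1j\sum_{a,b}\int(u-v)\varphi_{ab}U^{ab}+\frac1j\sum_{a,b}\int(v\varphi_{ab})U^{ab}=:\mathcal I_1+\mathcal I_2.
\]
Each sum has $j^2$ terms, and each $U^{ab}$ is, up to sign, a minor of order $j-1$. Hence
\begin{equation}\label{I1}
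|\mathcal I_1|\le jK\tau\int_{\spt\varphi}V_j=\frac\eta2\int_{\spt\varphi}V_j.
\end{equation}

The functions $v\varphi_{ab}$ are smooth and supported in $\spt\varphi$. They satisfy
\[
\|v\varphi_{ab}\|_{C^{2j-2}}\le L:=C(K/\eta)^{2j-1},
\]
and we may assume $L\ge1$. Apply the induction hypothesis to $v\varphi_{ab}/L$, with $\eta'=\eta/(2jL)$ in place of $\eta$. Since $K/\eta'\le C(K/\eta)^{2j}$, we get
\begin{align}
|\mathcal I_2|&\le jL\Big(\eta'\int_{\spt\varphi}V_{j-1}+C\Big(\frac K{\eta'}\Big)^{N_{j-1}}\Big)\notag\\
&\le\frac\eta2\int_{\spt\varphi}V_j+C\Big(\frac K\eta\Big)^{2j-1+2jN_{j-1}}.\label{I2}
\end{align}
The last exponent equals $N_j$. Adding \eqref{I1} and \eqref{I2} gives \eqref{interp}.
\end{proof}

\begin{prop}\label{prop-absorb}
Assume \eqref{K}, and let $1\le m\le n$ and $\Lambda\ge1$. Suppose that there are constants $a_j$ with $|a_j|\le\Lambda$ and
\begin{equation}\label{dominate}
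V_m(D^2u)\le\sum_{j=0}^ma_j\sigma_j(D^2u)\quad\text{in }B_2.
\end{equation}
Then $\displaystyle\int_{B_1}V_m(D^2u)\,dx\le C\Lambda^{N+1}K^N$.
\end{prop}

\begin{proof}
Let $\Phi(r)=\int_{B_r}V_m(D^2u)$. This is bounded on $[1,2]$ because $u\in C^2(B_3)$. For $1\le r<R\le2$, choose $\varphi\in C_c^\infty(B_R)$ with $\varphi\ge0$, $\varphi=1$ in $B_r$, and
\[
\|\varphi\|_{C^{2n}}\le L:=C(R-r)^{-2n}.
\]
The right side of \eqref{dominate} is a combination of at most $2^n$ principal minors, each of order at most $m$. Lemma \ref{lem-interp}, applied to $\varphi/L$, gives
\[
\Phi(r)\le\int\varphi\sum_ja_j\sigma_j(D^2u)\le2^n\Lambda L\Big(\eta\,\Phi(R)+C(K/\eta)^N\Big).
\]
Taking $\eta=(2^{n+1}\Lambda L)^{-1}$, we obtain
\[
\Phi(r)\le\frac12\Phi(R)+C\Lambda^{N+1}K^N(R-r)^{-2n(N+1)}.
\]
Now apply Lemma \ref{lem-iter}.
\end{proof}

\section{A key lemma}\label{sec-4}

To apply Proposition \ref{prop-absorb} to Eq.~\eqref{sum}, we need a combination of the $\sigma_j$ that dominates the minors. We use the trace of the linearized operator,
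\[
Q(\lambda)=\sum_{i=1}^n\frac{\partial P}{\partial\lambda_i}=\sum_{j=1}^k(n-j+1)c_j\sigma_{j-1}(\lambda).
\]

\begin{lem}\label{lem-key}
Under the hypotheses of Theorem \ref{thm-sum}, there is $c=c(n,P,\mathcal K)>0$ such that
\[
|Q(\lambda)|\ge c\,V_{k-1}(\lambda)\quad\text{for all }\lambda\in\RR^n\text{ with }P(\lambda)\in\mathcal K.
\]
\end{lem}

\begin{proof}
The root condition implies $c_k\ne0$. Order the entries so that $|\lambda_1|\ge\dots\ge|\lambda_n|$. Then $V_{k-1}(\lambda)$ is comparable to $W=\prod_{i<k}\max\{1,|\lambda_i|\}$.

If the lemma fails, there is a sequence of vectors $\lambda$ with $P(\lambda)\to a\in\mathcal K$ and $Q(\lambda)/W\to0$. Along a subsequence, the first $r$ entries tend to infinity in absolute value, and the remaining ones converge to some $\lambda'\in\RR^{n-r}$. There are two cases.

\medskip
\textit{Case 1: $r\le k-1$.} Here $W$ is comparable to $|\lambda_1\cdots\lambda_r|$ along the sequence, and
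\[
\frac{\sigma_j(\lambda)}{\lambda_1\cdots\lambda_r}\to\sigma_{j-r}(\lambda').
\]
In $n-r$ variables, put $\tilde P=\sum_jc_j\sigma_{j-r}$ if $r\ge1$, and $\tilde P=P-a$ if $r=0$. Put
\[
\tilde Q=\sum_i\partial_i\tilde P=\sum_j(n-j+1)c_j\sigma_{j-r-1}.
\]
Dividing $P(\lambda)-a$ and $Q(\lambda)$ by $\lambda_1\cdots\lambda_r$ and passing to the limit, we find
\[
\tilde P(\lambda')=\tilde Q(\lambda')=0.
\]

The restriction of $\tilde P$ to the diagonal is $\tilde p=\frac{(n-r)!}{n!}(p-a)^{(r)}$, and that of $\tilde Q$ is $\tilde p\,'$. By Rolle's theorem, $\tilde p$ has $k-r\ge1$ roots $t_l$, all real and simple. Lemma \ref{lem-GWS}, applied to $\tilde P+i\tilde Q$, gives $\zeta$ with $\operatorname{Im}\zeta\ge0$ and $\tilde p(\zeta)+i\tilde p\,'(\zeta)=0$. Since the roots are simple, $\tilde p(\zeta)\ne0$. Therefore
\[
i=\frac{\tilde p\,'(\zeta)}{\tilde p(\zeta)}=\sum_l\frac1{\zeta-t_l}.
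\]
The right side has nonpositive imaginary part, which is a contradiction.

\medskip
\textit{Case 2: $r\ge k$.} Let $\varrho=|\lambda_k|\to\infty$ and $\mu=\lambda/\varrho$. Along a further subsequence, the first $s\le k-1$ entries of $\mu$ tend to infinity in absolute value, and the others converge to $\mu'$. The vector $\mu'$ has at least $m:=k-s\ge1$ nonzero entries. Now $W$ is comparable to $\varrho^{k-1}|\mu_1\cdots\mu_s|$, and
\[
\sigma_j(\lambda)=\varrho^j\mu_1\cdots\mu_s\big(\sigma_{j-s}(\mu')+o(1)\big).
\]
Divide $P(\lambda)$ by $\varrho^k\mu_1\cdots\mu_s$, and $Q(\lambda)$ by $\varrho^{k-1}\mu_1\cdots\mu_s$. In the limit,
\[
\sigma_m(\mu')=\sigma_{m-1}(\mu')=0.
\]

The polynomial $g(t)=\prod_i(1+\mu_i't)=\sum_j\sigma_j(\mu')t^j$ has degree at least $m$ and only real roots. We have shown that $0$ is a multiple root of $g^{(m-1)}$. For a real-rooted polynomial, Rolle's theorem shows that a multiple root of the derivative is a multiple root of the polynomial. Applying this repeatedly gives $g(0)=0$. But $g(0)=1$.
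\end{proof}

\section{Proof of Theorem \ref{thm-area} and Theorem \ref{thm-sum}}\label{sec-5}

The following auxiliary lemma lets us pass from the gradient to a modulus of continuity. It uses the two-point method of Ishii--Lions \cite{IL}. A two-point function was applied to Eq.~\eqref{slag} in dimension three in \cite{LiWei}.

\begin{lem}\label{lem-grad}
Let $u\in C^2(B_5)$ satisfy \eqref{almost} and have modulus of continuity $\omega$. Then $|Du|\le C(n,\delta,\omega)$ in $B_3$.
\end{lem}

\begin{proof}
Let $\eps=\delta/(2n)$ and $a=1/\eps$. Choose $\rho\in(0,\frac12]$ with $\omega(\rho)<\eps/2$. Put $L=a\rho+\eps/\rho$ and $\psi(s)=Ls-as^2/2$. Then $\psi\ge0$ on $[0,\rho]$ and $\psi(\rho)\ge\eps$. For $x_0\in B_3$, consider
\[
\Psi(x,y)=u(x)-u(y)-\psi(|x-y|)-\frac\eps2|x-x_0|^2,\qquad|x-x_0|\le1,\quad|x-y|\le\rho.
\]
If $\Psi\le0$, then taking $x=x_0$ gives $|Du(x_0)|\le L$.

Suppose instead that $\Psi$ has a positive maximum. By the choice of constants, it is attained at an interior point with $x\ne y$. Let $X=D^2u(x)-\eps I$ and $Y=D^2u(y)$, with eigenvalues in decreasing order. If $\xi-\zeta$ is parallel to $x-y$, then the distance between $x+t\xi$ and $y+t\zeta$ is affine in $t$ near $t=0$. So for such $\xi,\zeta$,
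\begin{equation}\label{two}
\langle X\xi,\xi\rangle-\langle Y\zeta,\zeta\rangle+a|\xi-\zeta|^2\le0.
\end{equation}
Taking $\zeta=0$, and then $\xi=0$, gives $\lambda_n(X)\le-a$ and $\lambda_1(Y)\ge a$.

Fix $1\le j<n$, and write $\lambda=\lambda_j(X)$ and $\mu=\lambda_{j+1}(Y)$. Restrict $\xi$ to the span of the first $j$ eigenvectors of $X$, and $\zeta$ to the span of the last $n-j$ eigenvectors of $Y$. These pairs form a space of dimension $n$, and the parallelism imposes $n-1$ linear conditions. So \eqref{two} holds for some nonzero such pair, and it yields
\[
(\lambda+a)|\xi|^2-2a|\xi||\zeta|+(a-\mu)|\zeta|^2\le0.
\]
This quadratic form is therefore not positive definite. Hence $\lambda\le-a$, or $\mu\ge a$, or $a(\lambda-\mu)\le\lambda\mu$. In each case
\[
\arctan\lambda-\arctan\mu\le\eps.
\]
This is immediate in the first two cases. In the third, if $\lambda>\mu$, then $\lambda\mu>0$ and $\frac{\lambda-\mu}{1+\lambda\mu}\le\eps$.

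Summing over $j$, and using the bounds for $\lambda_n(X)$ and $\lambda_1(Y)$, we obtain
\[
F(D^2u(x))-F(D^2u(y))\le n\eps+F(X)-F(Y)\le-\pi+(2n+1)\eps<-\pi+2\delta.
\]
This contradicts \eqref{almost}.
\end{proof}

In the next two proofs we subtract $u(0)$, so that \eqref{K} holds with $K=1+4\|Du\|_{L^\infty(B_3)}$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm-area}}]
By \eqref{det} and \eqref{almost},
\[
\sum_{j=0}^n\cos\Big(\frac{j\pi}2-\Theta\Big)\sigma_j(D^2u)=V_n(D^2u)\cos\big(F(D^2u)-\Theta\big)\ge V_n(D^2u)\sin\delta.
\]
Thus \eqref{dominate} holds with $m=n$ and $\Lambda=1/\sin\delta$. Proposition \ref{prop-absorb} gives \eqref{area}. The last assertion follows from Lemma \ref{lem-grad}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-sum}}]
By Lemma \ref{lem-key}, $|Q(D^2u)|\ge cV_{k-1}(D^2u)\ge c$. Since $Q(D^2u)$ is continuous, it has a fixed sign in $B_5$. So \eqref{dominate} holds with $m=k-1$ and right side $\pm Q(D^2u)/c$. Proposition \ref{prop-absorb} bounds $\int_{B_1}V_{k-1}(D^2u)$, as required.
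\end{proof}

\section{Proof of Theorem \ref{thm-compact}}\label{sec-6}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-compact}}]
We proceed in four steps.

\medskip
\textit{Step 1: the limit current.} The sequence $u_\nu$ is locally equicontinuous, and the equation is invariant under $u\mapsto r^{-2}u(x_0+r\,\cdot)$. By Lemma \ref{lem-grad} and Theorem \ref{thm-area}, the gradients $Du_\nu$ and the areas of $\Gamma_{u_\nu}$ are uniformly bounded over each compact subset of $\Omega$. In particular, $u$ is locally Lipschitz.

By Lemma \ref{lem-gmt}, a subsequence of the currents $[\Gamma_{u_\nu}]$ converges to a special Lagrangian current $T$ without boundary in $\Omega\times\RR^n$. The gradient bound implies that $\Pi:\spt T\to\Omega$ is proper, and that $\Pi_\#T=[\Omega]$.

\medskip
\textit{Step 2: $\Reg T$ is connected and has multiplicity one.} Write $T=\sum_\alpha m_\alpha[M_\alpha]$. Here the $M_\alpha$ are the components of $\Reg T$, oriented by the calibration, and the $m_\alpha$ are positive integers. The boundary of $[M_\alpha]$ is a locally flat $(n-1)$-chain supported in $\Sing T$. Since $\mathcal H^{n-1}(\Sing T)=0$, this boundary vanishes by \cite[4.1.20]{Fe}.

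Let $\mathcal J$ be the Jacobian of $\Pi$ on $\Reg T$. It is analytic. It is nonnegative, because for $\phi\ge0$,
\[
T(\phi\,dx_1\wedge\dots\wedge dx_n)=\lim_\nu\int\phi(x,Du_\nu)\,dx\ge0.
\]
By Lemma \ref{lem-fu} applied to $[M_\alpha]$, the function $\mathcal J$ does not vanish identically on $M_\alpha$. The constancy theorem therefore gives $\Pi_\#[M_\alpha]=d_\alpha[\Omega]$ with an integer $d_\alpha\ge1$. Since $\sum m_\alpha d_\alpha=1$, there is a single component $M$, and its multiplicity is one.

\medskip
\textit{Step 3: proof of (1)--(3).} The set $Z=\{\mathcal J=0\}$ is a proper analytic subset of $M$, so it has dimension at most $n-1$. Define
\[
S=\Pi(Z\cup\Sing T).
\]
This set has dimension at most $n-1$, and it is relatively closed because $\Pi$ is proper on $\spt T$.

Over $\Omega\setminus S$, the map $\Pi|_M$ is a proper, orientation-preserving local diffeomorphism of degree one. So $\spt T$ is there the graph of an analytic map. By Lemma \ref{lem-gmt} (1) and (3), $Du_\nu$ converges to this map in $C^\infty_{\rm loc}(\Omega\setminus S)$. The map is therefore $Du$, and (2) holds.

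The set $Z\cup\Sing T$ is $\mathcal H^n$-null. Also $|S|=0$, and $\Pi$ is a local diffeomorphism on $M\setminus Z$. Hence $T$ has no mass over $S$. So $T$ is the current of integration over the graph of $Du|_{\Omega\setminus S}$, which proves (3).

Convergence of the mass measures now reads
\[
\int\varphi\,V_n(D^2u_\nu)\,dx\to\int_{\Omega\setminus S}\varphi\,V_n(D^2u)\,dx,\qquad\varphi\in C_c(\Omega).
\]
Each minor of $D^2u_\nu$ is dominated by $V_n(D^2u_\nu)$, and both converge almost everywhere. The generalized dominated convergence theorem gives convergence of the minors in $L^1_{\rm loc}$. For minors of order one, this shows that $u\in W^{2,1}_{\rm loc}$. Thus (1) holds. Since $T$, and hence $S$, is determined by $u$, these conclusions hold for the whole sequence.

\medskip
\textit{Step 4: proof of (4).} The set $S'=\Pi(\Sing T)$ is relatively closed and has dimension at most $n-2$. Fix $x_0\in\Omega\setminus S'$. The fiber $E=\spt T\cap\Pi^{-1}(x_0)$ is a nonempty compact analytic subset of $M$. By Lemma \ref{lem-BH}, it is a retract of an open set $W\subset\RR^{2n}$.

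For small $\rho$ and then large $\nu$, the graph $G_\nu$ of $Du_\nu$ over $B_\rho(x_0)$ lies in $W$. This follows from the gradient bound and the convergence of supports. By Lemma \ref{lem-gmt} (3), there are continuous maps $f_\nu:E\to G_\nu$ that converge uniformly to the identity. For large $\nu$, the inclusion $E\subset W$ is homotopic to $f_\nu$ along straight segments in $W$. Since $G_\nu$ is homeomorphic to a ball, the inclusion is null-homotopic. Composing with the retraction shows that $E$ is contractible.

Lemma \ref{lem-BH} now forces $\dim E=0$, so $E$ is a single point. Thus, over $\Omega\setminus S'$, the closed set $\spt T$ is the graph of a locally bounded map. Such a map is continuous. It equals $Du$ almost everywhere, so $u\in C^1(\Omega\setminus S')$.
\end{proof}

\section{A singular solution}\label{sec-7}

As in \cite{NV,WY13}, we solve a Cauchy problem and then rotate the gradient graph. We choose the data so that the rotated graph is vertical along a whole hypersurface.

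\begin{proof}[\textbf{Proof of Theorem \ref{thm-example}}]
It suffices to treat $n=3$. For $n>3$, take a three-dimensional example of phase $\frac{\Theta}{n-2}$ and add $\frac12\tan\big(\frac{\Theta}{n-2}\big)\sum_{i\ge4}x_i^2$.

Put $\vartheta=\Theta-\pi/2\in(-\pi,0)$ and $b=\tan(\vartheta/2)<0$. Let $F^{ij}=\partial F/\partial A_{ij}$, which is positive definite. For functions $h,g$ of $x'=(x_1,x_2)$, the Hessian of $h+sg$ in the variables $(x',s)$ is
\[
A_s=\begin{pmatrix}D^2h+sD^2g&Dg\\Dg^T&0\end{pmatrix}.
\]
Set $G(x',s)=F(A_s)$, and consider the system
\begin{equation}\label{system}
G(x',0)=F(A_0)=\vartheta,\qquad G_s(x',0)=\sum_{i,j\le2}F^{ij}(A_0)g_{ij}=0.
\end{equation}
The pair $\big(\frac b2|x'|^2,\frac12(x_1^2-x_2^2)\big)$ satisfies \eqref{system} at the origin. Since $F^{22}>0$, the system can be solved locally for $h_{22}$ and $g_{22}$. The Cauchy--Kovalevskaya theorem gives an analytic solution $(h,g)$ with the same Cauchy data as this pair on $\{x_2=0\}$, and the same $2$-jet at the origin. Then
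\[
G(0,s)=\arctan(b+s)+\arctan(b-s),\qquad G_{ss}(0,0)=\frac{-4b}{(1+b^2)^2}>0.
\]

Next solve
\[
F(D^2w^\eps)=\vartheta,\qquad w^\eps(x',0)=h+\frac\eps2|x'|^2,\qquad w_s^\eps(x',0)=g.
\]
Since $F^{33}>0$, the same theorem gives a solution that is analytic in $(x',s,\eps)$ near the origin. For $\eps=0$, expand the equation in powers of $s$ and use \eqref{system}. On $\{s=0\}$ we find, in turn,
\[
w^0_{ss}=0,\qquad w^0_{sss}=0,\qquad F^{33}(A_0)\,w^0_{ssss}=-G_{ss}.
\]
Hence $w^0_{ss}=-s^2\kappa(x',s)$, with $\kappa>0$ near the origin.

At $(x',s)=0$ the equation reads $2\arctan(b+\eps)+\arctan w^\eps_{ss}=\vartheta$. So $\partial_\eps w^\eps_{ss}<0$ near the origin. It follows that there are $r,c>0$ with
\[
w^\eps_{ss}\le-c(s^2+\eps)\qquad\text{for }|x'|\le r,\ |s|\le r,\ 0\le\eps\le r.
\]

Define the partial Legendre transform
\[
u^\eps(x',t)=\max_{|s|\le r}\big(w^\eps(x',s)+st\big).
\]
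We have $w_s^0(0,r)<0<w_s^0(0,-r)$. So for $(x',t)$ in a fixed small ball about the origin and all small $\eps\ge0$, the maximum is attained at a unique interior point. There
\[
t=-w^\eps_s,\qquad u^\eps_t=s,\qquad D_{x'}u^\eps=D_{x'}w^\eps.
\]
For $\eps>0$ the function $u^\eps$ is analytic. Its gradient graph is obtained from that of $w^\eps$ by the map $z_3\mapsto iz_3$. By \eqref{det} and continuity, $F(D^2u^\eps)$ is constant. At the origin, $D^2u^\eps=\operatorname{diag}(b+\eps,b+\eps,-1/w^\eps_{ss})$, so the constant is $\vartheta+\pi/2=\Theta$.

Finally, $u^\eps\to u^0$ uniformly as $\eps\to0$. For $\eps=0$ we have
\[
t+g(x')=\int_0^s\tau^2\kappa(x',\tau)\,d\tau.
\]
Thus $|u_t^0|$ is comparable to $|t+g(x')|^{1/3}$, and $u^0$ is not $C^{1,1}$ near any point of $\{t=-g(x')\}$.
\end{proof}

\section{Proof of Theorem \ref{thm-C2} and Theorem \ref{thm-rigid}}\label{sec-8}

The set $S$ may disconnect $\Omega$, as it does in Section \ref{sec-7}. Unique continuation still holds, because $\Reg T$ is connected.

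\begin{lem}\label{lem-uc}
In Theorem \ref{thm-compact}, suppose that $u$ equals a quadratic polynomial $q$ on a set of positive measure. Then $u=q$ in $\Omega$, and $u_\nu\to q$ in $C^\infty_{\rm loc}(\Omega)$.
\end{lem}

\begin{proof}
By analyticity, $u=q$ on some component of $\Omega\setminus S$. So the analytic map $y-Dq(x)$ vanishes on an open subset of the connected manifold $M$, and hence on all of $M$. Thus $Du=Dq$ almost everywhere, and $u=q$. Then $T=[\Gamma_q]$, and the set $S$ defined in Section \ref{sec-6} is empty.
\end{proof}

We also use an elementary fact. If $E_\nu\subset B_1$ and $|E_\nu|\ge\rho$, then the set $E_\infty$ of points lying in infinitely many $E_\nu$ has measure at least $\rho$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm-C2}}]
If either assertion fails, take solutions $u_\nu$ that violate it with $C=\nu$ and, in (2), with $\eps=1/\nu$. A subsequence converges locally uniformly in $B_5$ to some $u$, and Theorem \ref{thm-compact} applies.

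For (1), the compact set $S\cap\overline B_1$ is $\mathcal H^d$-null. So it is covered by finitely many open balls with $\sum r_i^d\le\rho$. On the rest of $\overline B_1$, the Hessians $D^2u_\nu$ converge uniformly. This is a contradiction.

For (2), we have $|u_\nu-q_\nu|\le1/\nu$ on sets $E_\nu\subset B_1$ with $|E_\nu|\ge\rho$. The coefficients of $q_\nu$ are bounded. Otherwise, normalizing along a subsequence would give a nonzero polynomial that vanishes on a set of positive measure. So we may assume $q_\nu\to q$, and then $u=q$ on $E_\infty$. By Lemma \ref{lem-uc}, $D^2u_\nu$ is uniformly bounded in $B_1$. This is again a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-rigid}}]
For $R\ge1$, the functions $u_R(x)=R^{-2}u(Rx)$ solve the same equation and satisfy $|Du_R|\le K(1+|x|)$. By Theorem \ref{thm-area},
\[
\mathcal H^n\big(\Gamma_u\cap\{|z|<R\}\big)\le R^n\int_{B_1}V_n(D^2u_R)\,dx\le CR^n.
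\]
Suppose that $u_{R_\nu}\to u_\infty$ locally uniformly, with $R_\nu\to\infty$. By Section \ref{sec-6}, $[\Gamma_{u_\infty}]$ is the limit of the dilations $R_\nu^{-1}\Gamma_u$. The volume bound and the monotonicity formula imply that this limit is a cone \cite{Si}. So $Du_\infty$ is homogeneous of degree one. Since $u_\infty(0)=0$, this proves (1).

For (2), choose $R_\nu\to\infty$ so that the sets $E_\nu=(R_\nu^{-1}E)\cap B_1$ have measure at least some $\rho>0$, and so that $u_{R_\nu}\to u_\infty$ locally uniformly. On $E_\infty$, the function $u_\infty$ equals the second-order part of $q$. By Lemma \ref{lem-uc}, $D^2u_{R_\nu}\to D^2q$ uniformly in $B_1$. Therefore, for every $x\in\RR^n$,
\[
D^2u(x)=D^2u_{R_\nu}(x/R_\nu)\to D^2q.
\]
Hence $u$ is a quadratic polynomial.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
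\bibitem{Alm} F. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{BT} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{BOS} A. Bhattacharya, G. Orriols, A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.
\bibitem{BH} A. Borel, A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).
\bibitem{CWY} J. Chen, M. Warren, Y. Yuan, \emph{A priori estimate for convex solutions to special Lagrangian equations and its application}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{DZ} W. Dong, R. Zhang, \emph{Interior Hessian estimates for Hessian quotient equations}, arXiv:2608.19087.
\bibitem{Fan} Z. Fan, \emph{Geometric regularity for semi-convex viscosity solutions to the special Lagrangian equation}, arXiv:2609.07458.
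\bibitem{FLW} Z. Fan, C. Li, Z. Wang, \emph{Failure of interior H\"older and gradient estimates for the subcritical special Lagrangian equation}, arXiv:2609.01531.
\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fu} J. H. G. Fu, \emph{Monge--Amp\`ere functions I}, Indiana Univ. Math. J. 38 (1989).
\bibitem{GG} M. Giaquinta, E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982).
\bibitem{HL} R. Harvey, H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).
\bibitem{LiWei} C. Li, W. Wei, \emph{Sharp small-height estimates for subcritical special Lagrangian equations in dimension three}, arXiv:2610.01986.
\bibitem{LW1} Z. Li, K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.
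\bibitem{LW2} Z. Li, K. Wu, \emph{Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations}, arXiv:2610.18252.
\bibitem{Lo} S. \L ojasiewicz, \emph{Triangulation of semi-analytic sets}, Ann. Scuola Norm. Sup. Pisa 18 (1964).
\bibitem{MY} X. Mei, J. Yan, \emph{Interior $C^2$ estimate for semi-convex solutions to a class of Hessian quotient equations in arbitrary dimensions}, arXiv:2604.23349.
\bibitem{MS} C. Mooney, O. Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, Duke Math. J. 173 (2024).
\bibitem{MSh} C. Mooney, R. Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, arXiv:2510.17202.
\bibitem{Mo} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{NV} N. Nadirashvili, S. Vl\u adu\c t, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).
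\bibitem{QY} G. Qiu, J. Yan, \emph{Interior estimates for Hessian quotient equations}, arXiv:2609.24549.
\bibitem{QYZZ} G. Qiu, J. Yan, X. Zhou, R. Zhu, \emph{Rigidity for semiconvex entire solutions of Hessian quotient equations}, arXiv:2611.31992.
\bibitem{RS} Q. I. Rahman, G. Schmeisser, \emph{Analytic theory of polynomials}, Oxford Univ. Press, 2002.
\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{TW} N. Trudinger, X.-J. Wang, \emph{Hessian measures I}, Topol. Methods Nonlinear Anal. 10 (1997).
\bibitem{WY13} D. Wang, Y. Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. 135 (2013).
\bibitem{WY14} D. Wang, Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014).
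\bibitem{WaY} M. Warren, Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Y} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. 134 (2006).
\end{thebibliography}

\end{document}
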